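\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Area-minimising cones over non-equatorial hyperspheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct singular area-minimising hypercones which are topologically trivial: the link is an embedded minimal sphere in $S^N$, smoothly isotopic to the equator but not totally geodesic. Hence an area-minimising hypersurface can be the image of a hyperplane under a bi-Lipschitz homeomorphism of the ambient space and still be singular. The construction works for $N=km$, with $k\ge2$ arbitrary and $m$ large. In particular Chern's spherical Bernstein problem has a negative answer in a set of dimensions of density one, which includes infinitely many odd ones.
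\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following question: must a singularity of an area-minimising hypersurface be visible in its topology? We begin with the notions needed to state it precisely.

Let $\Gamma\subset S^N$ be a closed, connected, embedded minimal hypersurface and let
$$C(\Gamma):=\{\rho\,\vartheta:\ \rho\ge0,\ \vartheta\in\Gamma\}\subset\R^{N+1}.$$
This cone is singular at the origin unless $\Gamma$ is an equator. It bounds an open set $E$, and it is \textit{area-minimising} if ${\rm Per}(E,B)\le{\rm Per}(F,B)$ for every ball $B$ and every set $F$ with $F\triangle E\Subset B$. It is \textit{strictly stable} if the first eigenvalue $\lambda_0$ of $-\Delta_\Gamma-|A_\Gamma|^2$ satisfies
\begin{equation}\label{strict}
\lambda_0+\Big(\frac{N-2}{2}\Big)^2>0 .
\end{equation}

\begin{definition}
The cone $C(\Gamma)$ is topologically trivial if $\Gamma$ is smoothly isotopic in $S^N$ to an equator.
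\end{definition}

Chern's \textit{spherical Bernstein problem} \cite{Ch} asks whether an embedded minimal $(N-1)$-sphere in $S^N$ has to be an equator. This is true for $N=3$ by a theorem of Almgren \cite{Al}. Equivariant methods gave the following counterexamples.

\begin{theorem}[\cite{H1,H2,To}]\label{th-known}
If $N\in\{5,7\}$, or if $N\ge4$ is even, then $S^N$ contains an embedded minimal hypersphere which is not an equator.
\end{theorem}

Hsiang and Sterling \cite{HSt} went on to find non-equatorial hyperspheres whose cones are stable. For the regularity theory of Plateau's problem, however, the relevant cones are the minimising ones, and to our knowledge it has remained open whether a singular minimising hypercone can be topologically trivial. The classical examples, namely the Simons and Lawson cones and the other isoparametric minimising cones, are not. The topology of the link enters Solomon's study of minimal foliations of $\R^{N+1}$ \cite{So}. It also enters the density bound of Ilmanen and White \cite{IW}, which assumes that one side of the cone is not contractible. For recent work on regular minimising hypercones we refer to \cite{Niu}.

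Our main result answers the question.

\begin{theorem}\label{th-main}
For every integer $k\ge2$ there exists $m_0$ with the following property. If $m\ge m_0$ and $N=km$, then there is an embedded minimal hypersurface $\Gamma\subset S^N$ such that
\begin{enumerate}
\item $\Gamma$ is smoothly isotopic to an equator, but it is not an equator;
\item $C(\Gamma)$ is area-minimising and strictly stable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-main}
\begin{enumerate}
\item In every Euclidean space of sufficiently large dimension there is a singular area-minimising hypersurface which is the image of a hyperplane under a bi-Lipschitz homeomorphism of the space.
\item The spherical Bernstein problem has a negative answer for a set of dimensions $N$ of natural density one. This set contains, for instance, all large multiples of $3$.
\item For $N$ as in Theorem \ref{th-main}, there are smooth properly embedded area-minimising hypersurfaces of $\R^{N+1}$ which are diffeomorphic to $\R^N$ and asymptotic to a non-flat cone with an isolated singularity.
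\end{enumerate}
\end{corollary}

\begin{remark}\em
For $k=2$ our spheres have the symmetry used in \cite{To}, and only their minimising property is claimed to be new. For large odd $N$ we know of no earlier non-equatorial embedded minimal hypersphere. We do not compute $m_0$, and Theorem \ref{th-main} does not cover every large $N$: prime dimensions, for example, are left out.
\end{remark}

As $m\to\infty$, the equation for invariant minimal hypersurfaces converges after rescaling to an equation of self-shrinker type in a space of fixed dimension, with an \textit{anisotropic} Gaussian weight. We find an S-shaped solution of the limit equation, diffeomorphic to a hyperplane, and we perturb it to finite $m$. The resulting spheres have curvature $O(\sqrt N)$, while a calibration of the cone tolerates curvature of order $N$.

The perturbation requires control of the Jacobi fields of the limit. Here we use the method by which Agudelo and Rizzi \cite{AR} prove nondegeneracy of invariant hypersurfaces asymptotic to Lawson cones. One splits the Jacobi equation into spherical harmonics, and excludes solutions by a maximum principle on the unbounded hypersurface, using a positive function supplied by a geometric deformation. In \cite{AR} the deformation is a dilation; here it is a translation.

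The other ingredients also have precedents. The shooting argument is in the tradition of \cite{H2,HSt,To,An}. Obtaining Gaussian weights from spheres of large dimension is a classical device; compare \cite[Section 6]{Pe}. The calibration in Section \ref{sec-min} is a special case of Lawlor's curvature criterion \cite{La}.

The paper is organised as follows. Section \ref{sec-not} introduces the symmetries and the limit equation, which is solved in Section \ref{sec-ex}. Section \ref{sec-nd} treats its Jacobi fields. In Section \ref{sec-pert} we pass to finite $m$, and in Section \ref{sec-min} we prove Theorem \ref{th-main} and Corollary \ref{cor-main}.

\section{Preliminaries and notations}\label{sec-not}

We fix $k\ge2$ and put $N=km$ and $\eps:=(N-1)^{-1/2}$. Constants $c,C>0$ may depend on $k$ but never on $m$. For a bilinear form, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm. Points of $\R^{N+1}$ are written $(y,t)$, with $y=(y_1,\dots,y_k)\in(\R^m)^k$ and $t\in\R$.

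Let $S_\eps$ be the sphere $S^{N-1}=\{|y|=1\}$, with the metric $g$ equal to $\eps^{-2}$ times the round one. We define $x:S_\eps\to\R^{p+1}$ and groups $G\subset O(N)$, $W\subset O(p+1)$ as follows.
\begin{itemize}
\item If $k=2$, then $p=1$, $G=O(m)\times O(2)$ acts on $\R^m\otimes\R^2$, $W=O(2)$, and
$$x:=\frac1{2\eps}\big(|y_1|^2-|y_2|^2,\ 2y_1\cdot y_2\big).$$
\item If $k\ge3$, then $p=k-2$, $W$ is the permutation group on $k$ letters, $G=O(m)^k\rtimes W$, and
$$x:=\frac{\sqrt k}{2\eps}\Big(|y_i|^2-\frac1k\Big)_{1\le i\le k}\in\Big\{\sum_i x_i=0\Big\}\cong\R^{p+1}.$$
\end{itemize}
The $G$-invariant functions on $S_\eps$ are the $W$-invariant functions of $x$. Since $W$ acts irreducibly,
\begin{equation}\label{no12}
\text{there are no non-zero $W$-invariant spherical harmonics of degree $1$ or $2$.}
\end{equation}

The components of $x$ are restrictions of harmonic quadratic forms. In orthonormal coordinates of $\R^{p+1}$ they satisfy
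\begin{equation}\label{x-id}
\Delta x=-2(1+\eps^2)x,\qquad \nabla x_i\cdot\nabla x_j=Q_{ij}(\eps x),\qquad \eps|x|+|\nabla x|+\eps^{-1}\|\nabla^2x\|\le C,
\end{equation}
where $Q$ is a polynomial matrix, independent of $m$, with $Q(0)={\rm Id}$. Indeed $Q_{ij}(\eps x)=\delta_{ij}-4\eps^2x_ix_j$ for $k=2$. For $k\ge3$ one uses that $q_i=|y_i|^2$ satisfies $\nabla q_i\cdot\nabla q_j=4(q_i\delta_{ij}-q_iq_j)$ on the round sphere. In particular $x$ is a submersion over any fixed ball when $\eps$ is small. Since $\dim S_\eps=\eps^{-2}$, we also have $|\nabla^2x|\le C$.

We rescale the metric of $S^N$ by $\eps^{-2}$ as well. Away from the poles we use the functions $x=x(y/|y|)$ and $z:=t/(\eps|y|)$. With $\lambda:=1+\eps^2z^2$, a function $\Phi(x,z)$ satisfies
\begin{align*}
|\nabla\Phi|^2&=\lambda\, Q_{ij}\Phi_i\Phi_j+\lambda^2\Phi_z^2,\\
\Delta\Phi&=\lambda\big(Q_{ij}\Phi_{ij}-2(1+\eps^2)x_i\Phi_i+(\lambda\Phi_z)_z-z\Phi_z\big).
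\end{align*}
Given a bounded hypersurface $\Sigma\subset\R^{p+1}\times\R$, let $H_\eps(\Sigma)$ be the mean curvature of its preimage in $S^N$. Computing ${\rm div}(\nabla\Phi/|\nabla\Phi|)$ for a defining function $\Phi$, we see that $H_\eps$ is a quasilinear elliptic operator. On bounded sets its coefficients converge smoothly, as $\eps\to0$, to those of
\begin{equation}\label{H0}
H_0(\Sigma):=H_\Sigma-(2x,z)\cdot\nu_\Sigma,\qquad H_\Sigma={\rm div}\,\nu_\Sigma .
\end{equation}
Solutions of the linearisation of $H_0=0$ will be called \textit{Jacobi fields}.

Unlike $H_\eps$ when $k\ge3$, the operator $H_0$ is invariant under the whole group $O(p+1)$. We set
$$r:=|x|,\qquad \omega(r):=r^pe^{-r^2},\qquad f(r):=-\frac{\omega'}{\omega}=2r-\frac pr,\qquad r_0:=\sqrt{p/2}.$$
Then $f'\ge2$, $f(r_0)=0$, $f'(r_0)=4$, and $\omega$ is maximal at $r_0$. A rotational hypersurface solves $H_0=0$ when its profile $(r(s),z(s))$, parametrised by arc length, solves
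\begin{equation}\label{ode}
r'=\cos\alpha,\qquad z'=-\sin\alpha,\qquad \alpha'=f(r)\sin\alpha+z\cos\alpha .
\end{equation}
The cylinder $r\equiv r_0$ is one solution. Along every solution,
\begin{equation}\label{flux}
M:=\omega(r)\sin\alpha\qquad\text{satisfies}\qquad M'=\omega z\cos^2\alpha .
\end{equation}
Where the profile is a graph $r=r(z)$, or a graph $z=-Y(r)$, the system becomes respectively
\begin{equation}\label{graphs}
\frac{r_{zz}}{1+r_z^2}=zr_z-f(r),\qquad\qquad \frac{Y_{rr}}{1+Y_r^2}=fY_r-Y .
\end{equation}

\section{Existence result for the limit equation}\label{sec-ex}

For $h\in\R$ let $\gamma_h$ be the solution of \eqref{ode} which leaves the axis orthogonally at height $h$, that is $r(0)=\alpha(0)=0$ and $z(0)=h$. This is the usual regular singular initial value problem for a radial graph, solved by contraction in the integrated form of \eqref{flux}. The solution is unique, depends smoothly on $h$, and generates a smooth hypersurface $\Sigma_h$. Moreover $\alpha'(0)=h/(p+1)$.

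For $h>0$ we restrict $\gamma_h$ to the maximal interval $(0,\sigma)$ on which $r>0$ and $0<\alpha<\pi$. There $z$ is strictly decreasing, so $\Sigma_h$ is embedded.

A \textit{turn} is a point where $\alpha=\pi/2$. At a turn $\alpha'=f(r)\neq0$, because $\gamma_h$ is not the cylinder. Hence turns persist under small changes of $h$, and they lie alternately in $\{r>r_0\}$ and $\{r<r_0\}$, starting with the former. The turns divide $\gamma_h$ into \textit{sheets}, on each of which $r$ is monotone. We split $(0,\infty)$ into the sets
\begin{align*}
\cA&:=\{h:\ \gamma_h\text{ has at least three turns}\},\\
\cS&:=\{h:\ \gamma_h\text{ has exactly two turns and }r\to\infty\},\\
\cB&:=(0,\infty)\setminus(\cA\cup\cS).
\end{align*}

\begin{proposition}\label{prop-shoot}
There is a compact interval $I\subset\cS$, possibly a single point, such that every neighbourhood of $I$ meets both $\cA$ and $\cB$.
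\end{proposition}

We need two lemmas.

\begin{lemma}\label{lem-M}
For every $h>0$, $z$ becomes negative along $\gamma_h$, and $M\to0$ as $s\to\sigma$.
\end{lemma}

\begin{proof}
If $M\ge c>0$ near $\sigma$, then $r$ stays in a compact subset of $(0,\infty)$ and $\sin\alpha$ is bounded below, so $\sigma=\infty$ and $z\to-\infty$. Since $M$ increases while $z>0$, this shows that $z$ becomes negative. Afterwards $M$ decreases.

Suppose that its limit is positive, and use $\tau=-z$ as a variable. Then $r_\tau=\cot\alpha$, and
$$(\log M)_\tau=-\tau r_\tau^2,\qquad(\arctan r_\tau)_\tau=\tau r_\tau-f.$$
The first identity gives $\int^\infty\tau r_\tau^2\,d\tau<\infty$. The second gives
$$\frac{d}{d\tau}\Big(\frac{f\arctan r_\tau}{\tau}+\log\omega\Big)=-\frac{f^2}{\tau}+\frac{f'r_\tau\arctan r_\tau}{\tau}-\frac{f\arctan r_\tau}{\tau^2}.$$
The bracket is bounded and the last two terms are integrable. Hence $\int^\infty(f^2+r_\tau^2)\,d\tau/\tau<\infty$, and $M\to\omega(r_0)=\max\omega$ along a sequence. This is impossible, because $M$ is strictly decreasing and never exceeds $\max\omega$.
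\end{proof}

\begin{lemma}\label{lem-trap}
There is $\eta>0$ with the following property. Assume that $\gamma_h$ has at most one turn in $(0,s_1]$, and that $z<0$ and $M<\eta\min\{1,|z|\}$ at $s_1<\sigma$. Then $h\in\cB$.
\end{lemma}

\begin{proof}
Choose $\eta$ such that $2\eta\le\omega(r_0/2)$ and $2\eta\le\int_{r_0/2}^{r_0}\omega\,dr$. If $h\notin\cB$, the second turn occurs after $s_1$. At this turn $\omega=M<\eta$, so $r<r_0/2$. The third sheet then crosses the whole interval $[r_0/2,r_0]$, and there $\sin\alpha\le1/2$. By \eqref{flux}, during the crossing $M$ decreases by
$$\int_{r_0/2}^{r_0}\omega|z|\cos\alpha\,dr\ge\eta|z(s_1)|>M(s_1).$$
This contradicts $M>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-shoot}]
\textit{Step 1: $\cA$ and $\cB$ are open.} For $\cA$ this is clear. If $\gamma_h$ has at most one turn, then by Lemma \ref{lem-M} the hypothesis of Lemma \ref{lem-trap} holds at some $s_1$, and this hypothesis is open in $h$.

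Suppose instead that $h\in\cB$ and $\gamma_h$ has two turns. On the third sheet $r$ increases to a finite limit, so $\alpha\to0$ by Lemma \ref{lem-M}, and therefore $\sigma<\infty$. At $\sigma$ we have $\alpha'=z<0$. Thus nearby curves also reach $\alpha=0$ after exactly two turns.

\textit{Step 2: small $h$ belong to $\cB$.} On compact intervals of $r$ we have $z=h\zeta(r)+o(h)$ in $C^1$, where $(\omega\zeta')'=-\omega\zeta$ and $\zeta(0)=1$. Hence $M=hM_1+o(h)$, with $M_1:=-\omega\zeta'$.

The function $M_1$ increases while $\zeta>0$. Since $\int^\infty dr/\omega=\infty$, the function $\zeta$ must change sign. After that, $M_1$ decreases and $|\zeta|$ increases as long as $M_1>0$. If $M_1\ge\eta|\zeta|$ held forever, then $M_1$ would be bounded below, so $\zeta\to-\infty$ while $M_1$ stays bounded, which is absurd. So there is $R$ such that $M_1>0$ on $(0,R]$, $\zeta(R)<0$ and $M_1(R)<\eta|\zeta(R)|$. For small $h$, Lemma \ref{lem-trap} applies at $r=R$.

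\textit{Step 3: large $h$ belong to $\cA$.} Consider the initial arc on which $r<r_0$ and $z>0$. There $\alpha<\pi/2$, and $\Psi:=z\cot\alpha-(r_0-r)$ is initially positive. With $\tau=-z$,
$$\Psi_\tau=-z(1+\cot^2\alpha)(f+z\cot\alpha).$$
This is positive at any zero of $\Psi$, because $f\le-2(r_0-r)$. Hence $\Psi>0$, which means that $(r_0-r)/z$ decreases. So the first sheet reaches $r_0$, and until then $z\ge h(r_0-r)/r_0$.

Fix a small $\delta>0$. On $[r_0-2\delta,r_0-\delta]$ we have $d\alpha/dr\ge\delta h/r_0-C\tan\alpha$. For large $h$ it follows that $\alpha>\pi/2-\delta$ somewhere in this interval, and there $M\ge\omega(r_0-2\delta)\cos\delta$. Since $M$ increases until $z=0$, its value at $z=0$ tends to $\max\omega$ as $h\to\infty$. In other words, $(r,\alpha)\to(r_0,\pi/2)$ at $z=0$.

Consequently, on any compact interval of $z$, the curve is a graph $r=r(z)$ converging to the cylinder. We divide $r-r_0$ by the norm of its Cauchy data at $z=0$. By \eqref{graphs}, any sequence $h\to\infty$ has a subsequence along which the quotient converges locally smoothly to a non-zero solution of $u''-zu'+4u=0$. Then $v=u'$ is a non-zero solution of
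$$v''-zv'+3v=0 .$$
One solution is $P=z^3-3z$. If $v$ is not a multiple of $P$, then $(v/P)'$ is a non-zero multiple of $e^{z^2/2}/P^2$, so $v$ vanishes in each of the four components of $\{P\ne0\}$. In either case $v$ has at least three simple zeros. Hence $\gamma_h$ has at least three turns for large $h$.

\textit{Step 4.} Put $h_+:=\inf\cA>0$ and $h_-:=\sup(\cB\cap(0,h_+))$. By Step 1, $I:=[h_-,h_+]$ has the required properties.
\end{proof}

\section{Nondegeneracy}\label{sec-nd}

Throughout this section $h\in\cS$, and $r_1>r_0>r_2$ are the radii of the two turns.

\begin{proposition}\label{prop-nd}
Let $e_\ell$ be a spherical harmonic of degree $\ell\ge3$ on $S^p$. If $\psi(s)e_\ell(x/r)$ is a smooth Jacobi field on $\Sigma_h$ and $|\psi|\le C(1+r)$, then $\psi=0$.
\end{proposition}

The barrier used in the proof is built from the next two lemmas.

\begin{lemma}\label{lem-r1}
We have $r_1^2<p+3$.
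\end{lemma}

\begin{proof}
Consider the first sheet if $z\ge0$ at the first turn, and the second sheet otherwise. On that sheet regard $S:=\sin\alpha$, $T:=|\cos\alpha|$ and $Z:=|z|$ as functions of $r\in[r_0,r_1]$. In both cases \eqref{ode} and \eqref{flux} give
$$Z_r=-S/T,\qquad(\omega S)_r=\omega ZT.$$
Thus $S_r=fS+ZT\ge0$, so $T_r\le0$ and $(ZT)_r\le-S$. As $T(r_1)=0$, we get $ZT\ge V:=\int_r^{r_1}S$. Therefore
$$(\omega V_r)_r+\omega V\le0 .$$

Put $\xi:=r-r_0$ and $\phi:=1-\xi^2/2-\xi^4/8$. Since $f\ge2\xi$ and $\phi_r\le0$ for $\xi\ge0$,
$$\omega^{-1}(\omega\phi_r)_r+\phi\ge\phi_{rr}-2\xi\phi_r+\phi=\tfrac78\xi^4\ge0 .$$
The positive zero $\xi_*$ of $\phi$ satisfies $\xi_*^2=2\sqrt3-2<3/2$. If $r_0+\xi_*\le r_1$, then $\omega(\phi_rV-\phi V_r)$ is non-decreasing on $[r_0,r_0+\xi_*]$. But it is positive at the left endpoint and non-positive at the right one. Hence $r_1<r_0+\x_*$ with $\x_*=\xi_*$, and $r_1^2\le2r_0^2+2\xi_*^2<p+3$.
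\end{proof}

We write the third sheet as $z=-Y_h(r)$, for $r>r_2$.

\begin{lemma}\label{lem-end}
On the third sheet $\alpha'<0$, and $r\tan\alpha\to\infty$ as $r\to\infty$. Moreover there is $X_0$ such that
$$0<Y_h\le r/2,\qquad0<\partial_rY_h\le1,\qquad|\partial_{rr}Y_h|\le2\qquad\text{for }r\ge X_0,\ h\in I .$$
\end{lemma}

\begin{proof}
The curvature $\kappa:=\alpha'$ satisfies
$$\kappa'=(f'-1)\sin\alpha\cos\alpha+\kappa\,(f\cos\alpha-z\sin\alpha).$$
On the third sheet the first term is positive. So if $\kappa\ge0$ at one point, then $\kappa>0$ afterwards, and $\kappa$ is increasing once $f>0>z$. This contradicts $\alpha<\pi/2$. Hence $\kappa<0$.

By \eqref{graphs}, $q:=fY_r-Y<0$, where $Y=Y_h$. In particular $Y>0$ for $r\ge r_0$. Since $f\ge3r/2$ for $r\ge2r_0$, we obtain $Y\le Cr^{2/3}$ and $Y_r\le Cr^{-1/3}$ there. The constant is uniform on $I$, by continuous dependence on $h$. For large $r$ it follows that
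$$q_r=(f'-1)Y_r+f(1+Y_r^2)q\le1+2q.$$
If $q\le-1$ at such an $r$, then $q\to-\infty$ exponentially, contradicting $q\ge-Y$. So $|q|\le1$, and $|Y_{rr}|\le2$.

Finally $Y$ and $\cos\alpha$ are increasing. By \eqref{flux} and Lemma \ref{lem-M}, for large $r$,
$$\omega\sin\alpha=\int_r^\infty\omega Y\cos\alpha\ \ge\ Y\cos\alpha\int_r^{r+1/r}\omega\ \ge\ c\,\frac{\omega Y\cos\alpha}{r}.$$
Thus $rY_r\ge cY$. This forces $Y\to\infty$, and then $r\tan\alpha=rY_r\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nd}]
Away from its tip, $\Sigma_h$ is a graph over a cylinder. The variation of its radius is $we_\ell$, where $w:=\psi/\sin\alpha$. (A horizontal translation corresponds to $w=1$ and $\ell=1$.) Linearising the first equation in \eqref{graphs}, and adding the angular term $r^{-2}\Delta_{S^p}$, we find
\begin{equation}\label{Jl}
J_\ell w:=\cL w+\Big(2-\frac{(\ell-1)(\ell+p)}{r^2}\Big)w=0,\qquad\cL w:=\Big(\frac{w_z}{1+r_z^2}\Big)_z-zw_z .
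\end{equation}
For $\ell\ge3$ the potential is at most $2-2(p+3)/r^2$.

Define $w_0:=r_2^2$ on the first two sheets and $w_0:=r^2$ on the third. This function is $C^1$, because $r_z=0$ at the second turn. On the first two sheets $r\le r_1$, so $J_\ell w_0<0$ by Lemma \ref{lem-r1}. On the third sheet $K:=r_{zz}/(1+r_z^2)=-\alpha'/\sin\alpha>0$, and \eqref{graphs} gives
$$\cL r=K(1-2\cos^2\alpha)-zr_z=-f-2K\cos^2\alpha\le-f .$$
Hence $\cL r^2=2r\cL r+2\cos^2\alpha\le-4r^2+2p+2$, and $J_\ell w_0\le-2r^2-4<0$.

The quotient $w/w_0$ tends to $0$ at the tip, since $\psi=O(r^\ell)$ and $\sin\alpha\sim hr/(p+1)$. It tends to $0$ at infinity by Lemma \ref{lem-end}. Suppose it has a positive maximum $b$. Then $bw_0-w\ge0$ vanishes at an interior point, while $J_\ell(bw_0-w)<0$ there. This is impossible; at the second turn one uses one-sided second derivatives. The same argument applies to $-w$, so $w=0$.
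\end{proof}

\section{Perturbation to finite dimension}\label{sec-pert}

The goal of this section is the following statement.

\begin{proposition}\label{prop-sphere}
For $m$ large, $S^N$ contains an embedded minimal hypersurface $\Gamma$ which is smoothly isotopic to an equator and is not an equator. In the round metric, $|A_\Gamma|\le C\sqrt N$ and the normal injectivity radius of $\Gamma$ is at least $c/\sqrt N$.
\end{proposition}

The convergence $H_\eps\to H_0$ holds only for bounded $x$. We therefore first solve the equation on the rest of the sphere, with estimates independent of the dimension.

Let $X$ be a large constant and let $\Omega_\eps:=\{r>X\}\subset S_\eps$. The hypersurface $z=-Y$ over $\Omega_\eps$ is the link of the Euclidean graph $t=U(y):=-\eps|y|\,Y(y/|y|)$, and $|DU|^2=\eps^2Y^2+|\nabla Y|^2$. The minimal surface equation for $U$ reads
\begin{equation}\label{ext}
\langle a(Y),\cH Y\rangle=0,\qquad\cH Y:=\nabla^2Y+\eps^2Yg,\qquad a(Y):=g-\frac{\nabla Y\otimes\nabla Y}{1+\eps^2Y^2+|\nabla Y|^2}.
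\end{equation}
Note that ${\rm tr}\,\cH Y=\Delta Y+Y$.

We also allow $\eps=0$. In that case $\Omega_0:=\{r>X\}\subset\R^{p+1}$, $\cH Y:=D^2Y$, and \eqref{ext} stands for the equation $H_0=0$, namely
$$\Delta Y-2x\cdot DY+Y-\frac{D^2Y(DY,DY)}{1+|DY|^2}=0 .$$
Boundary data on $\{r=X\}$ will be taken in the space $\mathcal X$ of $W$-invariant functions in $C^{2,\beta}(S^p)$, with $\beta\in(0,1)$ fixed.

For a function $B$ on $\Omega_\eps$ put $\mathcal PB:=\Delta B+\|\nabla^2B\|+|B|$. By \eqref{x-id},
\begin{equation}\label{r-est}
\Delta r\le-2r+C/r,\qquad|\nabla r|\le C,\qquad\|\nabla^2r\|\le C/r,\qquad\mathcal Pr\le-r+C/r .
\end{equation}

\begin{lemma}[Maximum principle]\label{lem-mp}
Given $\Lambda>0$, the following holds for $X$ large and $\eps\ge0$ small. Let $Y_1,Y_2$ solve \eqref{ext} in a subdomain of $\Omega_\eps$, with $|\cH Y_2|\le\Lambda$, and let $D:=Y_1-Y_2$. Then $D/r$ has no positive local maximum and no negative local minimum. If $\eps=0$, the domain is $\Omega_0$ and $D=O(r)$, then
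$$\sup_{\Omega_0}(\pm D/r)\le\max\Big\{0,\sup_{r=X}(\pm D/r)\Big\}.$$
The same conclusions hold for solutions $D$ of the linearisation of \eqref{ext} at $Y_2$.
\end{lemma}

\begin{proof}
For $\eps>0$ we have $\langle a(Y_1),\cH D\rangle+\langle a(Y_1)-a(Y_2),\cH Y_2\rangle=0$, and $|a(Y_1)-a(Y_2)|\le C(|\nabla D|+\eps|D|)$. So $D$ solves a linear elliptic equation $LD=0$, and by \eqref{r-est}
$$Lr\le\mathcal Pr+C\Lambda(1+\eps r)<0 .$$
This proves the first claim. For $\eps=0$ the same computation gives $Lr<0$, and also $Lr^2\le-3r^2+C\Lambda r+C<0$. The second claim follows by comparing $\pm D$ with $br+\eta r^2$, where $b$ is the right-hand side, and letting $\eta\to0$. The linearised equation has the same structure.
\end{proof}

\begin{lemma}\label{lem-ext}
There are $X>\max\{X_0,1+\sqrt{p+3}\}$ and a neighbourhood $\mathcal U\subset\mathcal X$ of the set of constants $\{Y_h(X):h\in I\}$ such that the following holds for $\eps\ge0$ small.
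\begin{enumerate}
\item For $\psi\in\mathcal U$, equation \eqref{ext} has an invariant solution $Y=Y[\eps,\psi]$ with boundary value $\psi$ and with $|Y|\le r$, $|\nabla Y|\le C$, $|\cH Y|\le\Lambda$. Lemma \ref{lem-mp} holds for these $\Lambda$ and $X$, so this solution is unique.
\item The trace $E_\eps(\psi):=Y[\eps,\psi]|_{r=X+1}\in\mathcal X$ is continuous in $(\eps,\psi)$.
\item For $h\in I$ let $E'_h\varphi$ be the trace at $r=X+1$ of the $O(r)$ solution, with boundary value $\varphi$, of the limit equation linearised at $Y_h$. Then $E_h'$ is compact on $\mathcal X$, and
$$\|E_\eps(\psi)-E_\eps(\tilde\psi)-E_h'(\psi-\tilde\psi)\|_{\mathcal X}=o(\|\psi-\tilde\psi\|_{\mathcal X})$$
as $\eps\to0$ and $\psi,\tilde\psi\to Y_h(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Until $X$ is fixed, constants do not depend on $X$. Let $\eps>0$, and let $\psi$ be within distance $1$ of some $Y_h(X)$, $h\in I$. Then $|\psi|\le X$.

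\textit{Height and gradient.} For a vector field $e$ with $|e|\le1$, consider the linear operator $L_eB:=\langle g-e\otimes e,\cH B\rangle$. It satisfies $L_eB\le\mathcal PB$. As $L_er<0$, it obeys the maximum principle on $\Omega_\eps$.

Put $\hat\psi:=\psi(x/r)$ and $B_\pm:=\pm\hat\psi+r-X$. Then $|B_\pm|\le r$ and $x\cdot D\hat\psi=0$, so \eqref{x-id} and \eqref{r-est} give $\mathcal PB_\pm\le-r+C/r<0$. Hence every solution with boundary value $\psi$ satisfies
$$|Y-\hat\psi|\le r-X.$$
In particular $|Y|\le r$, and $|\nabla Y|\le C$ on the boundary. On the link, $\nu_t:=(1+|DU|^2)^{-1/2}$ solves $\Delta\nu_t=-|A|^2\nu_t$, so its minimum is attained on the boundary. Therefore $\nu_t\ge c$ and $|\nabla Y|\le C$ everywhere.

\textit{Existence.} Let $TY$ be the solution $v$ of the linear problem $\langle a(Y),\cH v\rangle=0$ with boundary value $\psi$. For $b\in[0,1]$, the fixed points of $bT$ solve \eqref{ext} with boundary value $b\psi$, and the bounds above apply to them. The H\"older gradient estimate and the Leray--Schauder theorem \cite[Theorems 13.7 and 11.3]{GT}, used on invariant functions, give an invariant solution.

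\textit{Curvature.} In the variable $x$ the equations are uniformly elliptic on bounded sets, and their coefficients converge. So the solutions are bounded in $C^{2,\beta}$ on bounded subsets of $\{r\ge X\}$, uniformly as $\eps\to0$.

Let $\eps\to0$ and $\psi\to Y_h(X)$ with $h\in I$. Any limit of the solutions equals $Y_h$, by Lemma \ref{lem-mp} with $Y_2=Y_h$ and the bounds of Lemma \ref{lem-end}. So, for $\eps$ and $\mathcal U$ small depending on $X$, the first and second $x$-derivatives of $Y$ at $r=X$ are bounded by a constant independent of $X$. Since $|\nabla^2x|\le C$ and $|\eps^2Yg|=\eps|Y|\le C$, we get $|\cH Y|\le C$ on the boundary.

On the link, in the round metric, Simons' inequality \cite{Si} gives $\Delta|A|\ge(N-1-|A|^2)|A|$ wherever $A\ne0$. Thus $v:=|A|/\nu_t$ satisfies
$$\Delta v+2\nabla\log\nu_t\cdot\nabla v\ge(N-1)v,$$
and its maximum is attained on the boundary. By the gradient bound, $\eps|A|$ is comparable to $|\cH Y|$. We conclude that $|\cH Y|\le\Lambda$, with $\Lambda$ independent of $X$.

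We now fix $X$ according to Lemma \ref{lem-mp}. The solutions for $\eps=0$ are obtained as limits. This proves (1). Statement (2) follows from compactness, uniqueness and interior regularity.

\textit{Proof of (3).} The linearised problem is solved by exhaustion, with multiples of $r$ as barriers. Its solution is unique by Lemma \ref{lem-mp}, and $E_h'$ is compact by interior estimates.

Take sequences $\eps\to0$ and $\psi,\tilde\psi\to Y_h(X)$. By Lemma \ref{lem-mp}, the quotients
$$\frac{Y[\eps,\psi]-Y[\eps,\tilde\psi]}{\|\psi-\tilde\psi\|_{\mathcal X}}$$
are bounded in modulus by $r/X$. They solve linear equations which converge to the linearisation at $Y_h$. Subtract from each quotient the solution of the linearised problem with the same boundary value. By Schauder estimates, a subsequence of the differences converges, up to the boundary and smoothly in the interior, to an $O(r)$ solution with zero boundary value. That solution is zero, which proves (3).
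\end{proof}

We can now match the exterior solutions with the interior pieces.

\begin{proof}[Proof of Proposition \ref{prop-sphere}]
\textit{Step 1: the matching problem.} For $h$ near $I$, the curve $\gamma_h$ reaches $r=X+1$ on its third sheet, which we still write as $z=-Y_h(r)$. Let $D_h\subset\Sigma_h$ be the compact disc generated by $\gamma_h$ up to that point. We identify these discs with a fixed one, equivariantly and smoothly in $h$.

By Lemma \ref{lem-r1}, only the third sheet meets $\{r\ge X-1\}$. Choose an $O(p+1)$-equivariant vector field transverse to $D_h$, smooth in $h$, and equal to $-\partial_z$ for $r\ge X-1$. For a small $W$-invariant $u\in C^{2,\beta}(D_h)$, let $D_{h,u}$ be the graph of $u$ along this field. For $X\le r\le X+1$ it is given by $z=-(Y_h+u)$.

We look for $u$ and $\mu\in\R$ such that
\begin{equation}\label{match}
H_\eps(D_{h,u})=0,\qquad(Y_h+u)|_{r=X+1}-E_\eps\big((Y_h+u)|_{r=X}\big)=\mu,\qquad u(\text{tip})=0 .
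\end{equation}
For $\eps=0$ one solution is
$$u=0,\qquad\mu=\mu_0(h):=Y_h(X+1)-E_0(Y_h(X)).$$
Here $\mu_0(h)$ is a constant because $Y[0,Y_h(X)]$ is radial, by uniqueness. It vanishes for $h\in I$.

\textit{Step 2: the linearisation is invertible.} Let $\eps=0$ and $h\in I$. The linearisation of \eqref{match} in $(u,\mu)$ is a compact perturbation of a Dirichlet problem, with one extra unknown and one extra equation. So it is Fredholm of index zero.

It commutes with $O(p+1)$, so we may examine its kernel one spherical harmonic at a time. By \eqref{no12}, only the degrees $\ell=0$ and $\ell\ge3$ occur. For $\ell=0$, a smooth radial Jacobi field which vanishes at the tip is zero, and then $\mu=0$.

Let $\ell\ge3$. Consider the exterior linearised solution with boundary value $u|_{r=X}$. It agrees with $u$ at $r=X$ and at $r=X+1$, and hence in between, by Lemma \ref{lem-mp}. Together they form a Jacobi field on $\Sigma_h$ of growth $O(r)$, which vanishes by Proposition \ref{prop-nd}.

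By Lemma \ref{lem-ext}, the contraction proof of the implicit function theorem now applies at each point of the compact set $\{0\}\times I$. It gives a unique small solution $(u,\mu)(\eps,h)$ of \eqref{match} for $\eps$ small and $h$ near $I$. This solution is continuous in $(\eps,h)$, and it equals $(0,\mu_0(h))$ at $\eps=0$.

\textit{Step 3: the sign of $\mu_0$.} Let $h$ be near $I$ and $\tilde Y:=Y[0,Y_h(X)]$. Comparison with the zero solution gives $\tilde Y\ge0$. By \eqref{flux}, the function $\omega\tilde Y_r(1+\tilde Y_r^2)^{-1/2}$ has derivative $-\omega\tilde Y(1+\tilde Y_r^2)^{-1/2}$, and it tends to $0$ at infinity. Hence $\tilde Y_r\ge0$, so $\tilde Y>0$, and then $\tilde Y_r>0$.

We apply Lemma \ref{lem-mp} to $D=Y_h-\tilde Y$ along the third sheet. Note that $D(X)=0$ and $D(X+1)=\mu_0(h)$.

If $\mu_0(h)\ge0$, then $D/r$ is non-negative and non-decreasing for $r\ge X+1$. (When $\mu_0(h)=0$ we have $D\equiv0$.) So $\partial_rY_h\ge\tilde Y_r>0$, the third sheet cannot end with $\alpha=0$, and $h\notin\cB$. In the same way, if $\mu_0(h)\le0$ then $\partial_rY_h\le\tilde Y_r\le C$, there is no third turn, and $h\notin\cA$.

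By Proposition \ref{prop-shoot}, $\mu_0$ therefore takes both signs in every neighbourhood of $I$. The intermediate value theorem gives, for each small $\eps$, a value $h_\eps$ with $\mu(\eps,h_\eps)=0$. The $h_\eps$ lie in a fixed compact interval, and the corresponding functions $u_\eps$ tend to $0$ in $C^{2,\beta}$.

\textit{Step 4: the hypersphere.} For $h=h_\eps$ the interior and exterior solutions agree at $r=X$ and at $r=X+1$. By Lemma \ref{lem-mp} they agree in between. Their union is a closed, embedded, $G$-invariant minimal hypersurface $\Gamma\subset S^N$. The only $G$-invariant equator is $\{z=0\}$, while $z=h_\eps>0$ at the tip. So $\Gamma$ is not an equator.

The map $(x,z)$ is a proper submersion over $\{r\le X+1\}$, so isotopies of the disc lift to isotopies of its preimage. We deform $\Gamma$ in three stages.
\begin{itemize}
\item We cut off $u_\eps$, so that the disc coincides with $D_{h_\eps}$ on $\{r\le X\}$.
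\item The profile is now a graph $r=r(z)$, decreasing near the tip and near $r=X$. We interpolate linearly between $r(z)$ and a function with negative derivative which agrees with it near these two ends. The profile stays embedded, and it meets the axis only at the tip.
\item The result is a graph over all of $S_\eps$, and we shrink its height to zero.
\end{itemize}
Thus $\Gamma$ is smoothly isotopic to the equator.

\textit{Step 5: estimates.} We work in the rescaled metric of $S^N$. Since $\eps|z|\le C$ on $\Gamma$, near $\Gamma$ we have $|\nabla x|+|\nabla z|\le C$ and $\|\nabla^2x\|+\|\nabla^2z\|\le C\eps$. Hence $|\nabla^2x|+|\nabla^2z|\le C$.

It follows that, in a ball of radius $c$ around any of its points, $\Gamma$ is the zero set of a function $\Phi$ with
$$|\nabla\Phi|\ge c,\qquad|\nabla^2\Phi|\le C .$$
On the interior part we take a local defining function $\Phi(x,z)$ of $D_{h_\eps,u_\eps}$. On the exterior part we take $\Phi=z+Y$ and use Lemma \ref{lem-ext}(1).

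Therefore $|A_\Gamma|\le C$. Moreover, by Taylor's formula, the two open balls of a small fixed radius tangent to $\Gamma$ at any given point do not meet $\Gamma$. So the normal injectivity radius is at least $c$. Scaling back by $\eps$ completes the proof.
\end{proof}

\section{Minimising properties}\label{sec-min}

We shall use the following form of Lawlor's criterion \cite{La}, whose short proof we include.

\begin{lemma}\label{lem-cal}
Let $N\ge60$ and let $\Gamma\subset S^N$ be a closed, connected, embedded minimal hypersurface. Assume that $|A_\Gamma|\le N/10$ and that the normal injectivity radius of $\Gamma$ exceeds $\pi/N$. Then $C(\Gamma)$ is area-minimising and strictly stable.
\end{lemma}

\begin{proof}
We have $\lambda_0\ge-N^2/100$, which gives \eqref{strict}.

Let $\rho$ be the distance to the origin, $\theta$ the signed spherical distance to $\Gamma$, and $\kappa_i$ the principal curvatures of $\Gamma$. In the region $\{|\theta|\le\pi/N\}$ the Euclidean volume element is $\rho^N\mathcal J\,d\rho\,d\theta\,d\Gamma$, where
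$$\mathcal J=\prod_{i=1}^{N-1}(\cos\theta+\kappa_i\sin\theta).$$
There $|\kappa_i\tan\theta|\le1/2$, $\tan^2\theta\le2\theta^2$ and $\log\cos\theta\ge-\theta^2$. Using $\sum_i\kappa_i=0$, and $\log(1+u)\ge u-u^2$ for $|u|\le1/2$, we obtain
$$\mathcal J^2\ge1-2(N+2|A_\Gamma|^2)\theta^2\ge1-\Big(\frac1{30}+\frac1{25}\Big)N^2\theta^2 .$$
Let $\chi(\theta):=\cos(N\theta/2)$. Since $\frac3{4\pi^2}>\frac1{30}+\frac1{25}$,
$$\chi^2+\Big(\frac{\chi'}N\Big)^2=1-\frac34\sin^2\frac{N\theta}2\le1-\frac{3}{4\pi^2}N^2\theta^2\le\mathcal J^2 .$$
Define
$$\Xi:=\frac1{\mathcal J}\Big(\chi\,e_\theta-\frac{\chi'}N\,e_\rho\Big)\quad\text{for }|\theta|\le\frac\pi N,\qquad\Xi:=0\quad\text{elsewhere}.$$
Then $|\Xi|\le1$, and $\Xi$ is the unit normal along $C(\Gamma)$. For $|\theta|<\pi/N$,
$$\rho^N\mathcal J\,{\rm div}\,\Xi=\partial_\theta(\rho^{N-1}\chi)-\partial_\rho(\rho^N\chi'/N)=0 .$$
The normal component of $\Xi$ vanishes on $\{|\theta|=\pi/N\}$, and $\Xi$ is bounded near the origin. Hence ${\rm div}\,\Xi=0$ in $\R^{N+1}$ in the sense of distributions.

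Let $E$ be the side of the cone with outer normal $e_\theta$, and let $F\triangle E\Subset B$. For mollifications $\Xi_\delta$ of $\Xi$, the divergence theorem gives
$${\rm Per}(F,B)\ge\int_{\partial^*F\cap B}\Xi_\delta\cdot\nu_F=\int_{C(\Gamma)\cap B}\Xi_\delta\cdot\nu_E .$$
Since $\Xi$ is continuous near $C(\Gamma)\setminus\{0\}$, the right-hand side tends to ${\rm Per}(E,B)$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Take $\Gamma$ from Proposition \ref{prop-sphere}. For $m$ large we have $C\sqrt N\le N/10$ and $c/\sqrt N>\pi/N$, so Lemma \ref{lem-cal} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
(1) By isotopy extension, some diffeomorphism of $S^N$ maps the equator to $\Gamma$. Its homogeneous extension of degree one is a bi-Lipschitz homeomorphism of $\R^{N+1}$ which maps a hyperplane to $C(\Gamma)$. The products $C(\Gamma)\times\R^j$ are area-minimising, and they cover all higher dimensions.

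(2) For any $L$, Theorem \ref{th-main} covers all large $N$ having a prime factor at most $L$. The remaining integers have density $\prod(1-1/q)$, the product being over the primes $q\le L$. This tends to $0$ as $L\to\infty$.

(3) By Hardt and Simon \cite[Theorem 2.1]{HS}, each side of a minimising hypercone with an isolated singularity contains a smooth properly embedded minimising hypersurface. This hypersurface is asymptotic to the cone, and it meets each ray on that side exactly once, transversally. It is therefore diffeomorphic to a component of $S^N\setminus\Gamma$, which in our case is an open ball.
\end{proof}

\end{document}
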